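\documentclass{article}
\usepackage{amsmath,amssymb,a4wide,theorem}

{\theorembodyfont{\slshape}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{conjecture}[proposition]{Conjecture}}

\newcommand\qed{\hfill$\square$}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\bfv{{\mathbf v}}
\newcommand\calC{{\mathcal C}}
\newcommand\calX{{\mathcal X}}
\newcommand\hF{{\mathrm h_{\mathrm F}}}

\title{On Schmidt's Conjecture for Curves of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schmidt conjectured that a plane curve of positive genus, degree~$n$ and height~$H$ has $O_{n,\varepsilon}(H^\varepsilon)$ integer points. For curves with~$n$ distinct points at infinity we prove the bound $O_n(H^{16/n})$, which gives the conjectured estimate whenever ${n\ge16/\varepsilon}$. With no hypothesis at infinity, we obtain an exponent that depends only on the genus; in genus one it is $3.35$, whatever the degree.
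\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let ${F(x,y)\in\Z[x,y]}$ be an absolutely irreducible polynomial of total degree~$n$, whose coefficients do not exceed ${H\ge2}$ in absolute value. Denote by $N(F)$ the number of solutions of ${F(x,y)=0}$ in rational integers. By Siegel's theorem, $N(F)$ is finite if the curve ${F=0}$ has positive genus, or if it has at least three branches at infinity. We are interested in how fast $N(F)$ can grow with~$H$.

In genus one, Baker and Coates~\cite{BC70} bounded the size of the solutions. Schmidt~\cite{Sc92} improved their bound, studied the number of solutions, and proposed the following.

\begin{conjecture}[Schmidt]
\label{cschmidt}
If the curve ${F=0}$ has positive genus, then ${N(F)\ll_{n,\varepsilon}H^\varepsilon}$ for every ${\varepsilon>0}$.
\end{conjecture}

Small exponents are known for equations of special shape. For a Weierstrass equation of discriminant~$\Delta$, Helfgott and Venkatesh~\cite{HV06} obtained the bound $O(|\Delta|^{0.201})$. Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao~\cite{B20} lowered the exponent to $0.112$.

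For general equations, the available estimates have the form
\begin{equation}
\label{eold}
N(F)\ll_n H^{c(n)}.
\end{equation}
They follow from~\cite{Sc92} in genus one, from the work of R\'emond~\cite{Re10} in higher genus, and from that of Corvaja and Zannier~\cite{CZ03} for curves with three or more points at infinity. The conjecture asks for an arbitrarily small exponent, but in all general results known to us $c(n)$ grows with~$n$. The same defect is present in the effective form of Mordell's conjecture assumed in~\cite{Cu26}, where the exponent of~$H$ in the size of the solutions is $(15n)^{2\cdot10^9}$.

Our main result is that, under a mild condition at infinity, one can make $c(n)$ tend to~$0$.

\begin{theorem}
\label{tmain}
Let~$e$ be a positive integer with ${e\le n/3}$. Assume that every branch of the curve ${F=0}$ meets the line at infinity with multiplicity at most~$e$. Then
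$$
N(F)\ll_n H^{16e/n}.
$$
In particular, if ${n\ge3}$ and the homogeneous part of~$F$ of degree~$n$ has no multiple factors, then ${N(F)\ll_nH^{16/n}}$.
\end{theorem}

Thus, for curves transversal to the line at infinity, the estimate of Conjecture~\ref{cschmidt} holds with a given ${\varepsilon\le1}$ in every degree ${n\ge16/\varepsilon}$. The theorem also covers curves having ${s\ge3}$ branches at infinity, all conjugate over~$\Q$, to which Runge's method does not apply. For them ${e=n/s}$, and the bound reads $H^{16/s}$.

For arbitrary curves of positive genus we show that the exponent in~\eqref{eold} can be taken independent of the degree.

\begin{theorem}
\label{tgenus}
Let the curve ${F=0}$ have genus ${g\ge1}$. Then ${N(F)\ll_nH^{\kappa(g)}}$, where $\kappa(g)$ depends only on~$g$. One may take ${\kappa(1)=3.35}$.
\end{theorem}

Both theorems are unconditional. We do not prove Conjecture~\ref{cschmidt} itself, in which~$n$ is fixed and~$\varepsilon$ is arbitrary. Note that an exponent tending to~$0$ with~$n$ in Theorem~\ref{tgenus} would imply the whole conjecture. Indeed, replacing $F(x,y)$ by ${F(x+y^k,y)}$ makes the degree as large as we please, preserves $N(F)$ and the genus, and multiplies~$H$ by $O_{n,k}(1)$.

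To prove Theorem~\ref{tmain} we count small solutions by the theorem of Bombieri and Pila~\cite{BP89}, and very large ones by the method of Corvaja and Zannier~\cite{CZ02,CZ03}. The difficulty lies in between. The Puiseux expansions at infinity are only guaranteed to converge when~$|x|$ exceeds roughly~$H^{2n}$, whereas we need to work from ${|x|=H^{15e}}$ on. However, few branch points can lie beyond~$H^{O(e)}$, so only a fraction of the~$n$ sheets can be joined there. We show that this suffices for a gap principle. For Theorem~\ref{tgenus} we also need to bound the Faltings height of the Jacobian by ${g\log H+O_n(1)}$, however singular the plane curve may be.

\paragraph{Plan of the article}
Sections~\ref{snot} and~\ref{saux} contain the notation and some auxiliary facts. The gap principle is established in Section~\ref{sgap}, and Theorem~\ref{tmain} is deduced from it in Section~\ref{smany}. In Section~\ref{sjac} we estimate the height of the Jacobian, which settles Theorem~\ref{tgenus} for ${g\ge2}$. Genus one is treated in Section~\ref{sone}.

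\section{Notation and Conventions}
\label{snot}

In both theorems ${n\ge3}$. Except in Section~\ref{sgap}, implied constants depend only on~$n$, and on~$\varepsilon$ where it occurs. Since~$H$ is merely an upper bound for the coefficients, we assume it to be sufficiently large in terms of~$n$.

We may assume that the coefficients of~$F$ are coprime. Replacing $F(x,y)$ by ${F(x+ty,y)}$ for a suitable integer ${t\in[0,n]}$, we may also assume that the coefficient~$a$ of~$y^n$ is not~$0$. All complex solutions of ${F=0}$ then satisfy
\begin{equation}
\label{ey}
|y|\ll H\max\{1,|x|\}.
\end{equation}

Let~$C$ be the smooth projective model of our curve. The function~$x$ has degree~$n$ on~$C$. Its poles are the branches at infinity, and the order of a pole is the multiplicity with which the branch meets the line at infinity. We disregard the singular solutions, of which there are at most~$n^2$. The other integer solutions are viewed as elements of $C(\Q)$ and called \textsl{integer points}.

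Let~$x$ be a non-constant function on a smooth projective curve~$X$, and let ${R\ge1}$. An \textsl{$R$-end} of $(X,x)$ is a connected component~$W$ of the set
$$
\{P\in X(\C): R<|x(P)|\le\infty\}.
$$
The function ${z=1/x}$ maps~$W$ properly onto the disc ${|z|<1/R}$. The degree of this map is called the \textsl{degree} of~$W$. It equals the sum of the orders of the poles of~$x$ in~$W$. There are at most $\deg x$ ends for each~$R$.

\section{Auxiliary Results}
\label{saux}

\subsection{Small Points}

Bombieri and Pila \cite[Theorem~5]{BP89} proved that an absolutely irreducible curve of degree~$n$ has $O(T^{1/n+\varepsilon})$ integer points in a square of side ${T\ge1}$, uniformly in its coefficients. Together with~\eqref{ey} this gives the following.

\begin{proposition}
\label{psmall}
For ${B\ge1}$ there are $O\bigl((HB)^{1/n+\varepsilon}\bigr)$ integer points with ${|x|\le B}$. \qed
\end{proposition}

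\subsection{Branch Points}

As in Schmidt's work~\cite{Sc90} on Eisenstein's theorem, we locate the branch points through the discriminant. We use the product of its roots, rather than only the extreme one.

\begin{proposition}
\label{pends}
Every finite branch value~$\xi$ of ${x:C\to\PP^1}$ satisfies ${|\xi|<H^{2n-1}}$. If~$m$ is a positive integer and ${R=H^{(2n-1)/m}}$, then every $R$-end of $(C,x)$ contains at most~$m$ poles of~$x$.
\end{proposition}

\paragraph{Proof}
The $y$-discriminant ${D(x)\in\Z[x]}$ of~$F$ is non-zero, has degree at most ${n(n-1)}$, and has coefficients $O(H^{2n-2})$. Write~$e_P$ for the ramification index of~$x$ at~$P$. The sum of ${e_P-1}$ over the points above ${\xi\in\C}$ is at most the order of~$D$ at~$\xi$. By Landau's inequality for the Mahler measure of~$D$,
$$
\prod_{x(P)\ne\infty}\max\{1,|x(P)|\}^{e_P-1}<H^{2n-1}.
$$
This proves the first statement.

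Now let~$W$ be an $R$-end of degree~$\mu$ with~$q$ poles, and let~$\nu$ be the sum of ${e_P-1}$ over its other points. The last inequality gives ${R^\nu<R^m}$, so ${\nu\le m-1}$. By the Riemann--Hurwitz formula, the Euler characteristic of~$W$ is
$$
\mu-(\mu-q)-\nu=q-\nu.
$$
It is at most~$1$, because~$W$ is a connected non-compact surface. Hence ${q\le\nu+1\le m}$. \qed

\section{A Gap Principle}
\label{sgap}

We use interpolation determinants, in the manner of Bombieri and Pila~\cite{BP89} and of Laurent~\cite{La94}. Our points lie on an end which need not be a disc, and about which we know nothing but the degree. We therefore need a Schwarz lemma that involves only the degree.

\begin{lemma}
\label{lschwarz}
Let~$W$ be an $R$-end of $(X,x)$ of degree~$\mu$, and let ${M\ge\mu}$. Let ${f_1,\ldots,f_M}$ be holomorphic functions on~$W$ with ${|f_l|\le K_l}$, and let ${P_1,\ldots,P_M\in W}$ satisfy ${|x(P_i)|\ge B>R}$. Then
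$$
\bigl|\det\bigl(f_l(P_i)\bigr)\bigr|\le2\mu^MM!\,K_1\cdots K_M\left(\frac RB\right)^{\lambda},\qquad \lambda=\frac{M^2}{2\mu}-\frac M2.
$$
\end{lemma}

\paragraph{Proof}
The function ${\Phi(P_1',\ldots,P_M')=\det\bigl(f_l(P_i')\bigr)}$ is holomorphic on~$W^M$ and bounded by ${K=M!\,K_1\cdots K_M}$. For ${|\zeta|<B/R}$ there are~$\mu^M$ points of~$W^M$, counted with multiplicities, such that
$$
z(P_i')=\zeta z(P_i)\qquad(i=1,\ldots,M).
$$
Let $\sigma_j(\zeta)$ be the $j$-th elementary symmetric function of the values of~$\Phi$ at these points. It is holomorphic in~$\zeta$ and bounded by $(\mu^MK)^j$.

When~$\zeta$ is small, each~$P_i'$ is close to a pole of~$x$. Suppose that~$M_Q$ of them are close to the pole~$Q$, of order~$e_Q$. Their local coordinates at~$Q$ are $O(|\zeta|^{1/e_Q})$. Being alternating, $\Phi$ is divisible by the product over~$Q$ of the Vandermonde determinants of these coordinates. Since ${\sum M_Q=M}$ and ${\sum e_Q=\mu}$, the Cauchy--Schwarz inequality gives
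$$
\sum_Q\frac{M_Q(M_Q-1)}{2e_Q}\ge\lambda.
$$
Thus all our values of~$\Phi$ are $O(|\zeta|^\lambda)$ as ${\zeta\to0}$, and~$\sigma_j$ vanishes at~$0$ to order at least~$j\lambda$. The ordinary Schwarz lemma yields
$$
|\sigma_j(1)|\le\bigl(\mu^MK(R/B)^\lambda\bigr)^j.
$$
The number $\Phi(P_1,\ldots,P_M)$ is a root of the monic polynomial with coefficients $\pm\sigma_j(1)$. Its absolute value is therefore at most ${2\max_j|\sigma_j(1)|^{1/j}}$. \qed

\medskip

Fix positive integers~$d$ and~$A$, and real numbers~$\theta$ and~$\tau$ such that
\begin{equation}
\label{etau}
0<\theta<\frac12,\qquad \tau>\frac{1-\theta}{1-2\theta}.
\end{equation}

\begin{proposition}[Gap principle]
\label{pgap}
There exist ${\delta\in(0,1)}$ and ${c>0}$, depending only on ${d,A,\theta,\tau}$, with the following property. Let ${B\ge2}$ and ${1\le R\le B^{1/\tau}}$. Let~$X$ be a smooth projective geometrically connected curve over~$\Q$, and let ${x\in\Q(X)}$ have degree~$d$. Assume that ${\Q(X)=\Q(x,w)}$, where
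\begin{equation}
\label{ew}
w^d+G_{d-1}(x)w^{d-1}+\cdots+G_0(x)=0,
\end{equation}
and the polynomials ${G_i\in\Z[x]}$ have degrees at most~$A$ and coefficients at most~$B^A$ in absolute value. Then an $R$-end of $(X,x)$ of degree at most~$\theta d$ contains at most~$c$ rational points~$P$ with
$$
x(P)\in\Z,\qquad B\le|x(P)|\le B^{1+\delta}.
$$
\end{proposition}

\paragraph{Proof}
By~\eqref{etau} we can choose ${\delta\in(0,1)}$ so that
$$
\eta:=1-2\theta(1+\delta)-(1-\theta)/\tau>0.
$$
Let~$k$ be a positive integer, to be chosen later, and put ${M=dk}$. Implied constants in this proof depend only on~$d$ and~$A$. The~$M$ functions
\begin{equation}
\label{efun}
x^jw^i\qquad(0\le i<d,\quad 0\le j<k)
\end{equation}
are linearly independent. By~\eqref{ew} they take integer values at the points to be counted. Let ${V\in\Z}$ be the determinant of their values at any~$M$ of these points.

Put ${z=1/x}$ and ${u=z^Aw}$. Multiplying~\eqref{ew} by~$z^{Ad}$, we get a monic equation for~$u$ whose coefficients are polynomials in~$z$, bounded by ${(A+1)B^A}$ for ${|z|\le1}$. So~$u$ is holomorphic on our end, and ${|u|\le B^{O(1)}}$ there. It follows that
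$$
z^{k+Ad}x^jw^i=z^{k-j}z^{A(d-i)}u^i
$$
is holomorphic on the end and bounded by ${R^{-(k-j)}B^{O(1)}}$. The product of these~$M$ bounds is at most ${R^{-M^2/(2d)}B^{O(M)}}$.

We apply Lemma~\ref{lschwarz} to these functions; note that ${R<B}$, since ${\tau>1}$. Restoring the factors $x(P)^{k+Ad}$, we find
\begin{align*}
\log|V|&\le(1+\delta)\frac{M^2}d\log B-\frac{M^2}{2d}\log R-\frac{M^2}{2\theta d}\log\frac BR+O\bigl(M\log(MB)\bigr)\\
&\le-\frac{\eta M^2}{2\theta d}\log B+O\bigl(M\log(MB)\bigr).
\end{align*}
If~$k$ is large in terms of ${d,A,\theta,\tau}$, the right-hand side is negative for every ${B\ge2}$. Then ${V=0}$.

All such determinants being zero, some non-zero linear combination of the functions~\eqref{efun} vanishes at all our points. It has at most ${d(k+Ad)}$ poles, hence at most as many zeros. \qed

\section{Curves with Many Branches at Infinity}
\label{smany}

In this section all poles of~$x$ on~$C$ have order at most ${e\le n/3}$.

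\subsection{Large Points}

The next proposition is essentially due to Corvaja and Zannier~\cite{CZ02,CZ03}. We include the proof, since we need it in this particular form.

\begin{proposition}
\label{plarge}
There is ${c_1=c_1(n)}$ such that only $O(1)$ integer points have ${|x|>H^{c_1}}$.
\end{proposition}

We use the following consequence of Schmidt's quantitative Subspace Theorem~\cite{Sc89}. Heights of algebraic numbers are absolute and logarithmic.

\begin{theorem}[Schmidt]
\label{tsub}
Let ${0<\delta<1}$ and ${h\ge1}$. Let ${L_1,\ldots,L_M}$ be linear forms in~$M$ variables with determinant~$\pm1$, whose coefficients have heights at most~$h$ and lie in a subfield of~$\C$ of degree at most~$n$ over~$\Q$. There is ${c=c(M,n,\delta)}$ such that the vectors ${\bfv\in\Z^M}$ with
$$
|L_1(\bfv)\cdots L_M(\bfv)|<\|\bfv\|^{-\delta},\qquad\log\|\bfv\|>ch
$$
lie in at most~$c$ proper subspaces of~$\Q^M$.
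\end{theorem}

\paragraph{Proof of Proposition~\ref{plarge}}
The polynomial ${z^nF(1/z,u/z)}$ has the same coefficients as~$F$, and its leading coefficient in~$u$ is the constant~$a$. Its~$n$ roots are therefore series
$$
u(t)=a_0+a_1t+a_2t^2+\cdots,\qquad t^{e'}=z,
$$
where ${e'\le e}$ depends on the series. The coefficients of each series lie in a number field of degree at most~$n$. By the quantitative Eisenstein theorem, in the form given by Bilu and Borichev \cite[Theorem~6.3]{BB11}, the height of~$a_m$ is ${O\bigl((m+1)\log H\bigr)}$; in particular ${|a_m|\le H^{O(m+1)}}$. If~$c_1$ is large enough, then every integer point with ${|x|>H^{c_1}}$ can be written as ${\bigl(t^{-e'},t^{-e'}u(t)\bigr)}$ for one of these series. We fix the series and count the corresponding points.

Let~$\bfv$ be the vector of the monomials~$x^iy^j$ with ${j<n}$ and ${i+j\le2n}$. There are ${M=3n(n+1)/2}$ of them, and they are linearly independent on~$C$. Each is~$t^{-2ne'}$ times a power series in~$t$. Apply Gaussian elimination, by row exchanges and row additions, to the matrix of the first~$M$ coefficients of these series. We obtain forms ${L_1,\ldots,L_M}$ as in Theorem~\ref{tsub}, with ${h\ll\log H}$, such that $L_l(\bfv)$ has order at least ${l-1-2ne'}$ in~$t$. For~$c_1$ large, the bound for the~$a_m$ shows that at our points
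$$
|L_l(\bfv)|\le H^{O(1)}|t|^{l-1-2ne'}\qquad(l=1,\ldots,M).
$$
The exponents of~$|t|$ add up to ${M(M-1-4ne')/2}$. This is at least~$1$, because ${4ne'\le4n^2/3}$. Enlarging~$c_1$ and using~\eqref{ey}, we get
$$
|L_1(\bfv)\cdots L_M(\bfv)|\le H^{O(1)}|x|^{-1/n}<|x|^{-1/(2n)},\qquad |x|\le\|\bfv\|\le|x|^{5n}.
$$
After a last increase of~$c_1$, Theorem~\ref{tsub} applies with ${\delta=1/(10n^2)}$. So our points lie on $O(1)$ curves of degree at most~$2n$, none of which contains the curve ${F=0}$. B\'ezout's theorem completes the proof. \qed

\subsection{Proof of Theorem~\ref{tmain}}

Put
$$
m=\left\lfloor\frac n{3e}\right\rfloor,\qquad\theta=\frac{me}n,\qquad R=H^{(2n-1)/m}.
$$
Then ${m\ge1}$ and ${1/6<\theta\le1/3}$. By Proposition~\ref{pends}, every $R$-end of $(C,x)$ has degree at most ${me=\theta n}$. Since ${(6\theta-1)(2-5\theta)>0}$, the number ${\tau=15\theta/2}$ satisfies~\eqref{etau}. We have
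$$
R^\tau=H^b,\qquad b=15e\left(1-\frac1{2n}\right),
$$
so that ${1<b<15e}$.

By Proposition~\ref{psmall}, the number of integer points with ${|x|\le H^b}$ is $O(H^{(b+1)/n+\varepsilon})$. For small~$\varepsilon$ this is $O(H^{16e/n})$.

For every ${B\ge H^b}$, Proposition~\ref{pgap} applies with ${X=C}$, ${w=ay}$ and ${d=A=n}$. Summing over the ends, we find $O(1)$ integer points with ${B\le|x|\le B^{1+\delta}}$. The range ${H^b\le|x|\le H^{c_1}}$ is covered by $O(1)$ such intervals, and Proposition~\ref{plarge} accounts for the remaining points. \qed

\section{The Height of the Jacobian}
\label{sjac}

From now on~$C$ has genus ${g\ge1}$, and we drop the hypothesis at infinity. We assume that $C(\Q)$ is not empty, since otherwise there is nothing to count.

Let~$J$ be the Jacobian of~$C$. The invariant differentials of its N\'eron model form a lattice~$\Lambda$ in $H^0(C,\Omega^1)$. We give~$\Lambda$ the Euclidean norm defined by
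$$
\|\omega\|^2=\frac i2\int_{C(\C)}\omega\wedge\bar\omega.
$$
Up to an additive constant depending on~$g$, the Faltings height $\hF(J)$ of~$J$ over~$\Q$ is ${-\log\operatorname{covol}\Lambda}$.

\begin{proposition}
\label{pfal}
We have ${\hF(J)\le g\log H+O(1)}$.
\end{proposition}

\paragraph{Proof}
By Minkowski's theorem it suffices to show that ${\|\omega\|\gg H^{-1}}$ for every non-zero ${\omega\in\Lambda}$.

Let ${\calC\subset\PP^2_\Z}$ be defined by the homogenization of~$F$. It is integral and flat over~$\Z$. Let ${\calX\to\calC}$ be a resolution of singularities. A rational point of~$C$ gives a section of~$\calX$. Hence $\operatorname{Pic}^0_{\calX/\Z}$ is the identity component of the N\'eron model of~$J$, and its Lie algebra is $H^1(\calX,\mathcal O_\calX)$; see \cite[Theorems~9.5/4 and~8.4/1]{BLR90}. By duality, $\Lambda$ is the module of global sections of the dualizing sheaf of~$\calX$.

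The trace map embeds~$\Lambda$ in the corresponding module for~$\calC$, which is described by the adjunction formula. Thus
$$
\omega=\frac{U(x,y)\,dx}{F_y'(x,y)},\qquad U\in\Z[x,y],\quad U\ne0,\quad\deg U\le n-3.
$$

Let ${\xi\in\C}$ be such that $F(\xi,Y)$ has distinct roots. Expanding in partial fractions, we have
$$
\frac{U(\xi,Y)}{F(\xi,Y)}=\sum_{x(P)=\xi}\frac{(\omega/dx)(P)}{Y-y(P)}.
$$
We integrate over ${|\xi|,|Y|\le1}$ with respect to Lebesgue measure. On this set ${|F|\ll H}$. Also, the integral of ${|Y-y|^{-1}}$ over the unit disc is at most~$2\pi$ for every ${y\in\C}$. Using the Cauchy--Schwarz inequality, we obtain
$$
\iint|U|\ll H\int_{|\xi|\le1}\sum_{x(P)=\xi}\left|\frac\omega{dx}(P)\right|\le H\sqrt{\pi n}\,\|\omega\|.
$$
The left-hand side is ${\gg1}$, because~$U$ is a non-zero integer polynomial of bounded degree. \qed

\begin{corollary}
\label{cdisc}
If ${g=1}$, then the minimal discriminant~$\Delta$ of~$J$ satisfies ${|\Delta|\ll H^{12}}$, and
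$$
\#\bigl(J(\Q)/2J(\Q)\bigr)\ll H^{3.348}.
$$
\end{corollary}

\paragraph{Proof}
The formula for the Faltings height of an elliptic curve \cite[Proposition~1.1]{Si86} gives ${\log|\Delta|\le12\hF(J)+O(1)}$. By \cite[Theorem~1.2(a)]{B20}, the $2$-Selmer group of~$J$ has $O(|\Delta|^{0.279})$ elements. \qed

\paragraph{Proof of Theorem~\ref{tgenus} for ${g\ge2}$}
Let~$r$ be the rank of $J(\Q)$. Pazuki \cite[Corollary~1.3]{Pa15} proved that ${r\le c_2\max\{1,\hF(J)\}}$. Dimitrov, Gao and Habegger \cite[Theorem~1.1]{DGH21} proved that ${\#C(\Q)\le c_3^{1+r}}$. Both~$c_2$ and~$c_3$ depend only on~$g$. By Proposition~\ref{pfal} we may take ${\kappa(g)=gc_2\log c_3}$. \qed

\section{Curves of Genus One}
\label{sone}

Now let ${g=1}$. The function~$x$ may have a single pole, in which case the gap principle says nothing about $(C,x)$. Following Siegel's classical device, we pass to an unramified covering.

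An integer point~$P_0$, taken as the origin, makes~$C$ an elliptic curve. Let ${[2]:C\to C}$ be its duplication map, and put ${\tilde x=x\circ[2]}$. This function has degree~$4n$. We need an equation for the covering, but a crude estimate for its coefficients is enough, because the parameter~$A$ does not enter condition~\eqref{etau}.

\begin{lemma}
\label{lcover}
There is a positive integer ${A=A(n)}$ with the following property. If ${B\ge H}$ and ${|x(P_0)|\le B^2}$, then ${\Q(C)=\Q(\tilde x,w)}$, where~$w$ satisfies an equation as in Proposition~\ref{pgap}, with~$\tilde x$ in place of~$x$ and with ${d=4n}$.
\end{lemma}

\paragraph{Proof}
The functions~$x$ and~$y$ generate $\Q(C)$. Hence ${w_0=x+ty}$ generates it over $\Q(\tilde x)$ for some integer ${t\in[0,16n^2]}$. Fix~$t$.

Consider the affine space of all pairs $(F,P_0)$, where~$F$ is a polynomial of degree at most~$n$ and~$P_0$ is a point of the plane. Call a pair \textsl{admissible} if~$F$ is absolutely irreducible, has ${a\ne0}$, and defines a curve of genus one on which~$P_0$ is a non-singular point. These conditions are constructible over~$\Q$.

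Let~$Z$ be an irreducible $\Q$-subvariety of this space whose generic point is admissible. Over $\Q(Z)$, take the characteristic polynomial of~$w_0$ with respect to~$\tilde x$, and clear denominators. We get a relation ${G(\tilde x,w_0)=0}$ of degree~$4n$ in~$w_0$. Its coefficients may be taken to be polynomials over~$\Z$ in the coordinates of $(F,P_0)$. The normalization of the generic curve, its duplication map and this relation all extend over a dense open subset of~$Z$. After shrinking this subset, they specialize correctly at each of its points, and the degree of~$G$ in~$w_0$ does not drop.

By Noetherian induction, finitely many such subsets cover all admissible pairs. They depend only on~$n$ and~$t$. By~\eqref{ey}, the coordinates of our pair are integers bounded by~$B^{O(1)}$. So we obtain a relation ${G(\tilde x,w_0)=0}$ of degree~$4n$ in~$w_0$ and degree $O(1)$ in~$\tilde x$, with integer coefficients bounded by~$B^{O(1)}$. If $\ell(\tilde x)$ is its leading coefficient in~$w_0$, then ${w=\ell(\tilde x)w_0}$ is as required. \qed

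\paragraph{Proof of Theorem~\ref{tgenus} for ${g=1}$}
By Proposition~\ref{psmall} there are $O(H^{3+1/n+\varepsilon})$ integer points with ${|x|\le H^{3n}}$. Since ${n\ge3}$, this is $O(H^{3.35})$.

Let ${\delta\in(0,1)}$ be given by Proposition~\ref{pgap} for the number~$A$ of Lemma~\ref{lcover} and for
$$
d=4n,\qquad\theta=\frac14,\qquad\tau=\frac{3n}{2n-1}>\frac32.
$$
Fix ${B\ge H^{3n}}$, and fix an orbit of $2J(\Q)$ in $C(\Q)$. Let~$S$ be the set of integer points in this orbit with ${B\le|x|\le B^{1+\delta}}$. We claim that ${\#S=O(1)}$.

We may assume that~$S$ is not empty, and we take the origin~$P_0$ in~$S$. Every ${P\in S}$ is then $[2]P'$ for some ${P'\in C(\Q)}$, and ${\tilde x(P')=x(P)\in\Z}$. Since $[2]$ is unramified, $\tilde x$ has the same branch values as~$x$, and its poles have order at most~$n$.

Put ${R=H^{2n-1}}$, so that ${R\le B^{1/\tau}}$. By Proposition~\ref{pends}, $\tilde x$ is unramified over ${R<|\tilde x|<\infty}$. Therefore every $R$-end of $(C,\tilde x)$ contains exactly one pole, and its degree is at most ${n=\theta d}$. By Lemma~\ref{lcover} we may apply Proposition~\ref{pgap} to each of these ends, and the claim follows.

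Finally, Schmidt~\cite{Sc92} proved that all integer points satisfy ${\log\max\{1,|x|\}\le H^{O(1)}}$. So $O(\log H)$ intervals ${[B,B^{1+\delta}]}$ cover all the values ${|x|\ge H^{3n}}$ that occur. By Corollary~\ref{cdisc} there are $O(H^{3.348})$ orbits. Hence the number of integer points with ${|x|\ge H^{3n}}$ is ${O(H^{3.348}\log H)=O(H^{3.35})}$. \qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BC70}
A.~Baker, J.~Coates, Integer points on curves of genus~1, \textit{Proc. Cambridge Philos. Soc.} \textbf{67} (1970), 595--602.

\bibitem{B20}
M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman, Y.~Zhao, Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves, \textit{J. Amer. Math. Soc.} \textbf{33} (2020), 1087--1099.

\bibitem{BB11}
Yu.~Bilu, A.~Borichev, Remarks on Eisenstein, arXiv preprint, December 2011.

\bibitem{BP89}
E.~Bombieri, J.~Pila, The number of integral points on arcs and ovals, \textit{Duke Math. J.} \textbf{59} (1989), 337--357.

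\bibitem{BLR90}
S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, \textit{N\'eron Models}, Springer, 1990.

\bibitem{CZ02}
P.~Corvaja, U.~Zannier, A subspace theorem approach to integral points on curves, \textit{C. R. Math. Acad. Sci. Paris} \textbf{334} (2002), 267--271.

\bibitem{CZ03}
P.~Corvaja, U.~Zannier, On the number of integral points on algebraic curves, \textit{J. Reine Angew. Math.} \textbf{565} (2003), 27--42.

\bibitem{DGH21}
V.~Dimitrov, Z.~Gao, P.~Habegger, Uniformity in Mordell--Lang for curves, \textit{Ann. of Math.} \textbf{194} (2021), 237--298.

\bibitem{HV06}
H.~A.~Helfgott, A.~Venkatesh, Integral points on elliptic curves and $3$-torsion in class groups, \textit{J. Amer. Math. Soc.} \textbf{19} (2006), 527--550.

\bibitem{La94}
M.~Laurent, Linear forms in two logarithms and interpolation determinants, \textit{Acta Arith.} \textbf{66} (1994), 181--199.

\bibitem{Pa15}
F.~Pazuki, Heights, ranks and regulators of abelian varieties, arXiv:1506.05165.

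\bibitem{Re10}
G.~R\'emond, Nombre de points rationnels des courbes, \textit{Proc. London Math. Soc.} \textbf{101} (2010), 759--794.

\bibitem{Sc89}
W.~M.~Schmidt, The subspace theorem in Diophantine approximations, \textit{Compositio Math.} \textbf{69} (1989), 121--173.

\bibitem{Sc90}
W.~M.~Schmidt, Eisenstein's theorem on power series expansions of algebraic functions, \textit{Acta Arith.} \textbf{56} (1990), 161--179.

\bibitem{Sc92}
W.~M.~Schmidt, Integer points on curves of genus~1, \textit{Compositio Math.} \textbf{81} (1992), 33--59.

\bibitem{Si86}
J.~H.~Silverman, Heights and elliptic curves, in \textit{Arithmetic Geometry}, Springer, 1986, 253--265.

\bibitem{Cu26}
\textit{An explicit conditional height bound for perfect cuboids}, arXiv:2612.17510.

\end{thebibliography}
}

\end{document}
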